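\documentclass[a4paper]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}

\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Span}{span}

\title{There are spheres of arbitrarily large rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We construct \(r\) commuting, everywhere linearly independent vector fields on \(S^{n-1}\) whenever \(n=2^rl\) with \(l\geq 2^{r-1}\).
It follows that \(\R^2\) acts locally freely on \(S^7\), that \(S^3\) and the spheres \(S^{4j+1}\) are the only spheres of rank one in the sense of Milnor, and that the rank and the span of a sphere agree up to a bounded factor.
\end{abstract}

\maketitle

\section{Introduction}

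The span of a closed smooth manifold \(M\) is the largest number of vector fields on \(M\) which are linearly independent at every point.
If the fields are also required to commute, the resulting number is called the rank of \(M\).
Equivalently, \(\rank M\) is the largest \(r\) for which \(\R^r\) acts smoothly and locally freely on \(M\).

The span of the spheres was determined by Adams \cite{adams}.
If \(n\) is an odd multiple of \(2^v\) and \(v=4b+c\) with \(0\leq c\leq 3\), then
\begin{equation}
\label{eq:adams}
\Span S^{n-1}=8b+2^c-1\leq 2v+1.
\end{equation}

The notion of rank, and the problem of computing it for spheres, go back to Milnor.
Lima \cite{lima} proved in 1965 that \(S^3\) has rank one, although it is parallelizable.
Afterwards Rosenberg \cite{rosenberg} showed that \(S^1\times S^2\) has rank one, and the closed orientable manifolds with a locally free action of codimension one were described in \cite{rrw} and \cite{cr}.
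These results depend on the orbits having codimension one.

By \eqref{eq:adams}, a sphere of rank greater than one must have dimension \(4j+3\).
Isometric actions give no examples, because every torus action on a sphere has an orbit of dimension at most one.
As far as we know, it has remained open whether any sphere has rank greater than one.
The following theorem answers this question.

\begin{theorem}
\label{thm:main}
Let \(r\geq 1\) and \(n=2^rl\), where \(l\geq 2^{r-1}\) is an integer.
Then \(\R^r\) acts smoothly and locally freely on the standard sphere \(S^{n-1}\).
\end{theorem}

The case \(r=2\) covers \(S^7,S^{11},S^{15},\dots\).
Together with Lima's theorem and \eqref{eq:adams}, it gives a complete list of the spheres of rank one.

\begin{cor}
The sphere \(S^N\) has rank one if and only if \(N=3\) or \(N\equiv 1 \pmod 4\).
\end{cor}

If \(n\) is an odd multiple of \(2^v\) with \(v\geq1\), then Theorem~\ref{thm:main} always applies with \(r=\lceil v/2\rceil\).
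It applies with \(r=v\) as soon as \(n\geq 2^{2v-1}\).
Comparing with \eqref{eq:adams}, we obtain the order of magnitude of the rank of every sphere.

\begin{cor}
For all \(n\geq 2\) we have
\begin{equation*}
\tfrac14(\Span S^{n-1}-1)\leq \rank S^{n-1}\leq \Span S^{n-1}.
\end{equation*}
If \(n\) is an odd multiple of \(2^v\) and \(n\geq 2^{2v-1}\), then \(\frac14\) can be replaced by \(\frac12\).
\end{cor}

We do not determine the exact rank of \(S^{4j+3}\) for \(j\geq 1\).

Our method is taken from Wiemeler's proof \cite{wiemeler} that the equivariant homeomorphism type of a quasitoric manifold determines its diffeomorphism type.
He improves a torus action by cutting and pasting, which a priori changes the manifold.
But the pieces involved are products with discs and tori, so that the h- and s-cobordism theorems apply to them and show that only the action has changed.
We use this idea for actions of \(\R^r\).
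We glue pieces of the same kind so as to get rid of the orbits of small dimension, keeping track only of homotopy types and stable tangent bundles.
The s-cobordism theorem then identifies the result with a standard manifold.
This is also how we obtain the following actions, which are the building blocks for Theorem~\ref{thm:main}.

\begin{theorem}
\label{thm:blocks}
Let \(k\geq 2\) and let \(a\geq1\) be odd.
Then \(\R^k\) acts smoothly and locally freely on \(S^a\times D^s\) in each of the following cases:
\begin{enumerate}
\item \(a=1\) and \(s\geq 2k+1\);
\item \(a\geq 3\) and \(s\geq \max(a,2k)+2k+3\).
\end{enumerate}
\end{theorem}

Three further ingredients are classical.
The patching of commuting local torus actions comes from the F-structures of Cheeger and Gromov \cite{cg}.
Round handles are due to Asimov \cite{asimov}.
Our way of interpolating between two non-vanishing vector fields is the one which produces Reeb components.

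We close with an application to products.
Milnor also asked whether the rank of a product is the sum of the ranks of the factors, and Turiel and Wasserman \cite{tw} found a counterexample.
By restricting the actions of Theorem~\ref{thm:blocks} to the boundary, we get \(\rank (S^1\times S^{2k})\geq k\), whereas \(\rank S^1+\rank S^{2k}=1\).
So the difference is unbounded already for products of two spheres.

\section{Background on locally free actions and handle attachments}
\label{sec:background}

All manifolds and actions are \(C^\infty\).
We describe an action of \(\R^k\) by its commuting vector fields \(\alpha_u\), which depend linearly on \(u\in\R^k\).
The action is locally free if and only if \(\alpha_u\) has no zeros for \(u\neq0\).
An action on a manifold \(U\) is also regarded as an action on any product \(U\times Z\), trivial on \(Z\).

An action on a manifold with boundary is always assumed to be a product in some collar of the boundary.
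Every corner which occurs below is defined by collar coordinates in which the action is a product.
So corners can be rounded equivariantly, and we do this without further mention.

Put \(T^k=\R^k/\Z^k\).
A \emph{standard region} of an \(\R^k\)-action is a non-empty open subset of the form \(T^k\times\Omega\) on which \(\R^k\) acts by translations of the first factor.

\begin{lemma}
\label{lem:exchange}
Let \(A\) and \(U\) be compact manifolds with locally free \(\R^k\)-actions \(\alpha\) and \(\beta\).
Suppose that \(U\) is embedded with codimension zero in a manifold \(\Omega\) without boundary.
Then the action \(\alpha\) on \(A\times\Omega\) can be deformed through locally free actions to an action which equals \(\beta\) near \(A\times U\).
The deformation is supported in the product of \(A\) with an arbitrarily small neighborhood of \(U\).
\end{lemma}

\begin{proof}
Extend \(\beta\) as a product over an outer collar \(\partial U\times[0,1]\subset\Omega\).
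Let \(g:\Omega\rightarrow[0,1]\) be equal to one near \(U\), supported in \(U\cup(\partial U\times[0,1))\), and on the collar a function of the collar coordinate alone.
Both actions preserve \(g\), and they commute with each other.
Hence, for each \(w\in[0,1]\), the fields
\begin{equation*}
(1-wg)\alpha_u+wg\,\beta_u,\qquad u\in\R^k,
\end{equation*}
commute.
They have no zeros for \(u\neq 0\), because the two summands are tangent to different factors and the coefficients do not vanish simultaneously.
\end{proof}

\begin{lemma}
\label{lem:attach}
Let \(V\) be a compact manifold such that \(\partial V\) has a locally free \(\R^k\)-action with a standard region \(T^k\times\Omega\).
Let \(U\) be a compact manifold with non-empty boundary and with a locally free \(\R^k\)-action, and let \(U\times S^i\) be embedded in \(\Omega\) with codimension zero.
Choose a disc \(D^k\subset T^k\) and put
\begin{equation*}
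V'=V\cup_{D^k\times U\times S^i}(D^k\times U\times D^{i+1}).
\end{equation*}
Then \(\partial V'\) has a locally free \(\R^k\)-action which agrees with the given one outside a small neighborhood of \(T^k\times U\times S^i\) and the attached piece.
In particular, it has a standard region.
If the given action extends to a locally free action on \(V\), then the new one extends to a locally free action on \(V'\).
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:exchange} to \(A=T^k\) and \(U\times S^i\subset\Omega\).
Afterwards \(D^k\times U\times S^i\) is invariant, and \(\R^k\) acts on it through the factor \(U\) only.
So the action extends over \(D^k\times U\times D^{i+1}\).
For the last statement, first attach a collar \(\partial V\times[0,1]\) to \(V\) whose levels carry the actions of the deformation, made stationary near both ends.
\end{proof}

The embeddings needed in Lemma~\ref{lem:attach} come from the following general position statement.
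Let \(Z\) and \(\Omega\) be stably parallelizable, with \(Z\) closed and \(\dim\Omega\geq2\dim Z+1\).
Then every map \(Z\rightarrow\Omega\) is homotopic to an embedding, and finitely many such embeddings can be made disjoint.
The normal bundle is stably trivial and its rank exceeds \(\dim Z\).
So it is trivial, and every stable trivialization comes, up to homotopy, from a trivialization.

Finally, we need the s-cobordism theorem \cite{kervaire}: a compact h-cobordism of dimension at least six with vanishing Whitehead torsion is a product.
The Whitehead group of a free abelian group is zero \cite{bhs}.
We combine these facts as in \cite{wiemeler}.

\begin{lemma}
\label{lem:recognize}
Let \(Q\) be a compact manifold of dimension \(q\geq6\) which is built from handles of index at most \(q-3\).
Let \(Z\) be a point or a sphere of positive dimension, embedded in the interior of \(Q\) with trivial normal bundle of rank \(s\geq3\).
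If the inclusion of \(Z\) is a homotopy equivalence, then \(Q\) is diffeomorphic to \(Z\times D^s\).
\end{lemma}

\begin{proof}
Let \(C\) be the complement of an open tubular neighborhood of \(Z\).
The dual handles of \(Q\) have index at least three, so the pair \((Q,\partial Q)\) is two-connected.
Since also \(s\geq3\), the spaces \(\partial Q\), \(C\) and \(Z\times S^{s-1}\) are connected, and their fundamental groups map isomorphically to \(\pi=\pi_1(Q)\).
By excision, \(H_*(C,Z\times S^{s-1};\Z\pi)=0\).
Thus \(Z\times S^{s-1}\rightarrow C\) is a homotopy equivalence, and by duality so is \(\partial Q\rightarrow C\).
As \(\pi\) is trivial or infinite cyclic, \(C\) is a product.
\end{proof}

\section{The proof of Theorem~\ref{thm:main}}
\label{sec:main}

Here we deduce Theorem~\ref{thm:main} from Theorem~\ref{thm:blocks}, whose proof in Section~\ref{sec:blocks} does not depend on this section.
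For \(r=1\) we take the Hopf flow.
For \(r\geq2\) we show by induction that \(S^{n-1}\) has a locally free \(\R^r\)-action \emph{with a standard region}.

\subsection*{The case \(r=2\)}
Let \(n=4l\) with \(l\geq2\), and consider the Hopf bundle \(S^{n-1}\rightarrow\C P^{2l-1}\).
Trivialize it over a ball, with fiber coordinate \(\vartheta\in\R/\Z\).
In this ball choose \(l\) disjoint tubes \(S^{n-4}\times D^2\).
On \(D^2\) we use polar coordinates \(\rho\in[0,2]\) and \(\omega\in\R/\Z\).

The complement \(B\) of the open tubes in \(\C P^{2l-1}\) is connected, and
\begin{equation*}
\chi(B)=\chi(\C P^{2l-1})-l\,\chi(S^{n-4})=0.
\end{equation*}
The field \(\partial_\omega\) is tangent to \(\partial B\) and has no zeros there.
So along \(\partial B\) it is homotopic to the outward normal field through fields without zeros.
By Hopf's theorem it extends over \(B\) without zeros.
Let \(Y\) be the horizontal lift of the resulting field on \(\C P^{2l-1}\) for a connection which is trivial over the tubes, and let \(X\) generate the Hopf flow.
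Then \(X\) and \(Y\) commute, and they are linearly independent over \(B\).

The preimage of a tube is \(F\times D^2\) with \(F=S^1\times S^{n-4}\), and on it \(X=\partial_\vartheta\) and \(Y=\partial_\omega\).
We have \(F=\partial(S^1\times D^{n-3})\) and \(n-3\geq5\).
So Theorem~\ref{thm:blocks} provides commuting, everywhere independent fields \(X'\), \(Y'\) on \(F\).
Choose functions \(f,g:[0,2]\rightarrow[0,1]\) of \(\rho\) with \(f=1\) near \(0\), \(f=0\) on \([1,2]\), \(g=0\) on \([0,1]\) and \(g=1\) near \(2\).
On \(F\times D^2\) we replace \(X\) and \(Y\) by
\begin{equation*}
\tilde X=(1-g)X'+g\,\partial_\vartheta+g(1-g)\,\partial_\rho,\qquad \tilde Y=fY'+\partial_\omega.
\end{equation*}

For \(\rho\leq1\) these fields are \(X'\) and \(fY'+\partial_\omega\).
They commute, and they are independent because \(\partial_\omega\) vanishes only at \(\rho=0\), where \(f=1\).
For \(\rho\geq1\) we have \(\tilde Y=\partial_\omega\), while \(\tilde X\) does not depend on \(\omega\) and has no \(\partial_\omega\)-component.
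Moreover, \(\tilde X\) has no zeros: at each point it equals \(X'\), or equals \(\partial_\vartheta\), or has a non-zero \(\partial_\rho\)-component.
So the fields commute and are independent there as well.

Near \(\rho=2\) nothing has been changed.
Thus we have a locally free \(\R^2\)-action on \(S^{n-1}\), and the points with \(\rho\) slightly less than \(2\) form a standard region.

\subsection*{The induction step}
Assume that the statement holds for some \(r\geq2\).
Put \(k=r+1\) and let \(n=2^{k}l\) with \(l\geq2^r\).
Then \(n=2d+2d'\), where \(d\) and \(d'\) are multiples of \(2^r\) with
\begin{equation}
\label{eq:size}
d,d'\geq 2^{2r-1}\geq 2k+2.
\end{equation}
So \(S^{d-1}\) and \(S^{d'-1}\) have locally free \(\R^r\)-actions with standard regions.
We first build an \(n\)-manifold \(V_0\) with a locally free \(\R^k\)-action on its boundary.
Then we attach two pieces to \(V_0\) which turn it into a disc.

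Take variables \(x_1,x_2\in\R^d\) and \(x_3,x_4\in\R^{d'}\).
Let \(\kappa:[0,\infty)\rightarrow[0,1]\) vanish near \(0\) and be equal to one on \([1,\infty)\).
For \(u\in\R^r\), let \(A^i_u\) be the vector field in the variable \(x_i\) which is given in polar coordinates by \(\kappa(|x_i|)\) times the field of \(u\) on the sphere.
We use the same action on the sphere for \(i=1,2\), and likewise for \(i=3,4\).
The fields \(A^i_u\) commute and preserve all the radii \(|x_j|\).
Where \(|x_i|\geq1\), the field \(A^i_u\) is non-zero for \(u\neq0\) and commutes with \(\partial/\partial|x_i|\).

Let \(\Delta=\{|x_1|\leq3,\,|x_2|\leq3\}\subset\R^d\times\R^d\).
We add to \(\Delta\) the two \emph{arms}
\begin{equation*}
\{3\leq|x_i|\leq6,\ |x_j|\leq2\},\qquad \{i,j\}=\{1,2\}.
\end{equation*}
Then we glue their ends, using the radial collars, by
\begin{equation*}
(6z,y)\sim(y,6\tau z),\qquad z\in S^{d-1},\ |y|\leq2.
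\end{equation*}
Here \(\tau\in O(d)\) is chosen such that the resulting manifold \(P\) is orientable.

The manifold \(P\) deformation retracts onto the image \(\Sigma\) of the two axes.
This is an immersed \(d\)-sphere with trivial normal bundle and one double point, so \(\Sigma\simeq S^1\vee S^d\).
The tangent bundle of \(P\) is stably trivial on both summands.
Hence \(P\) is stably parallelizable.
In the same way we define \(\Delta'\), \(P'\) and \(\Sigma'\), using \(x_3\) and \(x_4\).

Next we define actions of \(\R^k=\R^r\times\R\) on \(P\) and \(P'\) by giving commuting fields \(X_u\), \(u\in\R^r\), and \(Y\).
Let \(e\) be the first basis vector of \(\R^r\).
Let \(\{i,j\}\) be \(\{1,2\}\) in the case of \(P\) and \(\{3,4\}\) in the case of \(P'\).
On \(\Delta\) and \(\Delta'\) we put
\begin{equation}
\label{eq:vertex}
X_u=A^i_u+A^j_u,\qquad Y=i\,A^i_e+j\,A^j_e.
\end{equation}
On the arm on which \(t=|x_i|\) lies in \([3,6]\) we put
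\begin{equation}
\label{eq:arm}
X_u=\lambda(t)A^i_u+A^j_u,\qquad Y=\mu_i(t)A^i_e+\nu_i(t)A^j_e+(-1)^i\varphi(t)\,\partial_t.
\end{equation}
The coefficient functions are chosen such that:
\begin{enumerate}
\item[(a)] \((\lambda,\mu_i,\nu_i,\varphi)\) equals \((1,i,j,0)\) near \(t=3\) and \((0,0,0,1)\) near \(t=6\);
\item[(b)] \(\lambda\geq0\) and \(\varphi\lambda'=0\);
\item[(c)] if \(\varphi(t)=0\), then \(\nu_i(t)=j\), and either \((\lambda(t),\mu_i(t))=(1,i)\) or \(\mu_i(t)=-1\).
\end{enumerate}
Such functions exist.
On \([3,4]\), let \(\varphi\) be a bump function, and move \(\mu_i\) from \(i\) to \(-1\) while \(\varphi>0\).
On \([4,5]\), keep \(\varphi=0\) and lower \(\lambda\) to \(0\).
On \([5,6]\), first raise \(\varphi\) to \(1\) and then move \(\mu_i\) and \(\nu_i\) to \(0\).

By (b), the fields \eqref{eq:arm} commute.
By (a), they agree with \eqref{eq:vertex} near \(t=3\).
Near \(t=6\) the field \(X_u\) involves only the variable \(y\), and \(Y\) equals \(\partial_t\) on one arm and \(-\partial_t\) on the other.
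So the fields are compatible with the gluing, although \(\tau\) need not be equivariant.

Let \(\R^k\) act diagonally on \(P\times P'\), and put
\begin{equation*}
V_0=(P\times\Delta')\cup(\Delta\times P')\subset P\times P'.
\end{equation*}
The faces of \(V_0\) are given by equations \(|x_i|=2\) or \(|x_i|=3\).
Near such a face the action is a product with respect to \(|x_i|\).
So, after rounding the corners, \(V_0\) is an invariant smooth \(n\)-manifold.
It deformation retracts onto \(\Sigma\vee\Sigma'\).

\medskip
\emph{Claim 1: The action on \(\partial V_0\) is locally free.}
\medskip

A point of \(V_0\) at which at most one of the four radii is \(\geq1\) is an interior point.
So consider a point at which at least two radii are \(\geq1\), and suppose that \(X_u+wY\) vanishes there, where \(w\in\R\).

If the point lies in \(\Delta\times\Delta'\), then the component of \(X_u+wY\) in the variable \(x_p\) is \(A^p_{u+pwe}\).
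So \(u+pwe=0\) for two different values of \(p\), which gives \(w=0\) and \(u=0\).

Otherwise \(t=|x_i|>3\) for exactly one \(i\), and \(|x_p|\geq1\) for some \(p\neq i\).
If \(w=0\), then the \(x_p\)-component is \(A^p_u\), and so \(u=0\).
Assume that \(w\neq0\).
Then the \(\partial_t\)-component shows that \(\varphi(t)=0\).
By (c), the \(x_p\)-component is \(A^p_{u+pwe}\), so that \(u=-pwe\).
The \(x_i\)-component is therefore
\begin{equation*}
w\,(\mu_i(t)-p\lambda(t))\,A^i_e.
\end{equation*}
By (b) and (c), the number \(\mu_i(t)-p\lambda(t)\) either equals \(i-p\) or is at most \(-1\).
So this component is not zero, a contradiction.
Claim 1 follows.

\medskip
Let \(P_0\subset P\) be the neighborhood of \(\Sigma\) on which \(\min(|x_1|,|x_2|)<1\), and define \(P_0'\subset P'\) in the same way.

\medskip
\emph{Claim 2: The action on \(\partial V_0\) can be changed to a locally free action with two disjoint standard regions}
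\begin{equation*}
P_0\times(T^k\times E_0)\subset P\times\partial\Delta'\quad\text{\emph{and}}\quad (T^k\times E_0')\times P_0'\subset\partial\Delta\times P',
\end{equation*}
\emph{where \(E_0\) and \(E_0'\) are open discs.}
\medskip

Consider the subset \(\{|x_3|=3,\ 2<|x_4|<3\}\) of \(\partial\Delta'\cap\partial P'\).
Since the action on \(S^{d'-1}\) has a standard region, this subset contains an open product of \(T^r\times T^r\) with a disc, on which \((u,w)\in\R^k\) acts as the translation by \((u+3we,u+4we)\).
This formula defines an injective homomorphism \(T^k\rightarrow T^r\times T^r\), and a subtorus is a direct factor.
So the subset contains a standard region \(T^k\times E\), where \(E\) is an open disc.
We choose it away from the corners of \(P'\).

The face \(P\times T^k\times E\) lies in \(\partial V_0\), apart from the rounding near \(\partial P\).
The action on it is the sum of the action \(\gamma\) on \(P\) and the translation action on \(T^k\).
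Let \(\theta:[0,6]\rightarrow[0,1]\) vanish on \([0,1]\) and be equal to one on \([\frac32,6]\).
Then
\begin{equation*}
h=1-\theta(|x_1|)\,\theta(|x_2|)
\end{equation*}
is a well-defined smooth \(\gamma\)-invariant function on \(P\).
It equals one on \(P_0\) and vanishes near \(\partial P\).
Let \(\psi:E\rightarrow[0,1]\) have compact support and be equal to one on a smaller open disc \(E_0\).

We replace the summand \(\gamma\) by \((1-h\psi)\gamma\).
The fields still commute, because \(h\psi\) is invariant.
The action remains locally free, because its \(T^k\)-component is unchanged.
Now \(P_0\times T^k\times E_0\) is a standard region.

The second region is obtained by exchanging the roles of \(P\) and \(P'\).
The first modification and region lie over the interior of \(P\), and the second ones over \(\partial P\).
So they are disjoint, and Claim 2 follows.

\medskip
Identify \(\Sigma\) with \((S^{d-1}\times S^1)/(S^{d-1}\times\{*\})\), and let \(c:S^{d-1}\times S^1\rightarrow\Sigma\) be the quotient map.
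The manifold \(\Omega=P_0\times E_0\) is stably parallelizable.
Its dimension is \(n-1-k=d+s\), where, by \eqref{eq:size},
\begin{equation*}
s=d+2d'-1-k\geq d+3k+3.
\end{equation*}
By general position, \(c\) is homotopic in \(\Omega\) to an embedding with a tubular neighborhood \(U\times S^1\), where \(U=S^{d-1}\times D^s\).
The number \(d-1\) is odd and at least \(2k\).
So \(U\) has a locally free \(\R^k\)-action by Theorem~\ref{thm:blocks}.

We attach \(D^k\times U\times D^2\) to \(V_0\) as in Lemma~\ref{lem:attach}, and we make the corresponding attachment in the second standard region.
Let \(V\) be the result.
Then \(\partial V\) has a locally free \(\R^k\)-action with a standard region.

It remains to identify \(V\).
The space
\begin{equation*}
\Sigma\cup_c(S^{d-1}\times D^2)=(S^{d-1}\times D^2)/(S^{d-1}\times\{*\})
\end{equation*}
is contractible, and \(V\) is homotopy equivalent to the wedge of this space and its analogue for \(\Sigma'\).
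So \(V\) is contractible.
Moreover, \(V\) is obtained from the disc \(\Delta\times\Delta'\) by attaching the products of
\begin{equation*}
S^{d-1}\times D^1,\quad S^{d'-1}\times D^1,\quad S^{d-1}\times D^2,\quad S^{d'-1}\times D^2
\end{equation*}
with discs.
These consist of handles of index at most \(\max(d,d')+1\leq n-3\).
By Lemma~\ref{lem:recognize}, \(V\) is diffeomorphic to \(D^n\).
Hence \(\partial V\) is the standard sphere \(S^{n-1}\), and the induction is complete. \qed

\section{The proof of Theorem~\ref{thm:blocks}}
\label{sec:blocks}

Since we may multiply with discs, it is enough in each case to construct the action for one value of \(s\) which does not exceed the stated bound.

\subsection*{The case \(a=1\)}
Let \(\R^k\) act on \(V=T^k\times D^{k+2}\) by translations.
The torus \(T^k\) embeds in \(\R^{k+1}\) as a two-sided hypersurface.
So we can choose in \(S^{k+1}=\partial D^{k+2}\) a disc \(D^{k+1}\) and, disjoint from it, a copy of \(U=T^k\times D^1\).
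We give \(U\) its own translation action.

Apply Lemma~\ref{lem:exchange} to \(\partial V=T^k\times S^{k+1}\) and \(U\), and insert the deformation in a collar of \(\partial V\).
This gives a new locally free action on \(V\).
For this action \(\partial V\) contains the two disjoint invariant submanifolds
\begin{equation*}
T^k\times D^{k+1}\quad\text{and}\quad D^k\times U,
\end{equation*}
where \(D^k\) is a disc in the first factor of \(V\).
Both are equivariantly diffeomorphic to \(T^k\times D^{k+1}\) with the translation action.
The inclusion of the first one into \(V\) is a homotopy equivalence.
The inclusion of the second one is null-homotopic, since it factors through \(D^k\times D^{k+2}\).

Attach \(T^k\times D^{k+1}\times[0,1]\) equivariantly to \(V\) along these two submanifolds.
The result \(W\) has a locally free \(\R^k\)-action.
After composing one of the attaching maps with a reflection of \(D^{k+1}\), if necessary, \(W\) is orientable.

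The manifold \(W\) is homotopy equivalent to the mapping torus of a constant map \(T^k\rightarrow T^k\).
This mapping torus is the cone on \(T^k\) with its apex identified with a point of its base.
So \(W\simeq S^1\).
An embedded circle which generates \(\pi_1(W)\) has trivial normal bundle.
Furthermore, \(W\) has dimension \(2k+2\geq6\), and it is built from handles of index at most \(k+1\leq(2k+2)-3\).
By Lemma~\ref{lem:recognize}, \(W\) is diffeomorphic to \(S^1\times D^{2k+1}\).

\subsection*{The case \(a\geq3\)}
Put \(m_0=\max(2a-1,\,a+2k)\) and \(L=S^1\vee S^2\vee\dots\vee S^{a-1}\).

\medskip
\emph{Claim: Let \(Q\) be a compact connected stably parallelizable manifold with a locally free \(\R^k\)-action, and let \(f:L\rightarrow Q\) be continuous.
Let \(m\geq m_0\) and \(m>\dim Q\).
Then the mapping cone of \(f\) is homotopy equivalent to a compact stably parallelizable manifold of dimension \(m+k+1\) which has a locally free \(\R^k\)-action and is built from handles of index less than \(m\).}
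\medskip

Put \(b=m-\dim Q\geq1\) and \(V=Q\times D^{k+b+1}\), and embed \(T^k\times D^b\) in \(S^{k+b}\).
Apply Lemma~\ref{lem:exchange} with \(A=Q\) and \(U=T^k\times D^b\), and insert the deformation in a collar of the face \(Q\times S^{k+b}\).
We obtain a locally free action on \(V\) whose restriction to \(\partial V\) has a standard region \(T^k\times\Omega\).
Here \(\Omega\) is the interior of \(Q\times D^b\), slightly shrunk.
It is a stably parallelizable \(m\)-manifold, and \(\{*\}\times\Omega\rightarrow V\) is a homotopy equivalence.

For \(1\leq j\leq(a-1)/2\) let \(Z_j=S^1\times S^{2j-1}\), and let \(f_j\) be the composition
\begin{equation*}
Z_j\rightarrow Z_j/(S^1\times\{*\})\simeq S^{2j-1}\vee S^{2j}\subset L\xrightarrow{\,f\,}Q\simeq\Omega.
\end{equation*}
We have \(\dim Z_j\leq a-1\) and \(m\geq2a-1\).
By general position, the \(f_j\) are homotopic to embeddings with disjoint tubular neighborhoods
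\begin{equation*}
U_j\times S^{2j-1},\qquad U_j=S^1\times D^{m-2j}.
\end{equation*}
Since \(m-2j\geq2k+1\), each \(U_j\) has a locally free \(\R^k\)-action by the case \(a=1\).

Attach the round handles \(D^k\times U_j\times D^{2j}\) to \(V\) as in Lemma~\ref{lem:attach}.
The result \(Q'\) has a locally free \(\R^k\)-action.
Every stable trivialization of the normal bundle of \(Z_j\) comes from a trivialization.
So we may choose the product structures of the tubular neighborhoods such that a given stable framing of \(V\) extends over the cores \(S^1\times D^{2j}\).
Then \(Q'\) is stably parallelizable.
Its handles have index at most \(\max(\dim Q,a)<m\).

Finally, \((S^1\times D^{2j})/(S^1\times\{*\})\) is contractible.
So, up to homotopy, attaching \(S^1\times D^{2j}\) along \(f_j\) is the same as attaching the cone on \(S^{2j-1}\vee S^{2j}\) along \(f\).
Therefore \(Q'\) is homotopy equivalent to the mapping cone of \(f\), as claimed.

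\medskip
We apply the claim twice.
First take \(Q=S^1\times D^{2k+1}\), a constant map \(f\), and \(m=m_0\).
This is allowed, because \(m_0\geq2k+3\).
We get a manifold \(Q_1\) of dimension \(m_0+k+1\) with
\begin{equation*}
Q_1\simeq S^1\vee S^2\vee\dots\vee S^a=L\vee S^a.
\end{equation*}
Next take \(Q=Q_1\), the inclusion of \(L\) as \(f\), and \(m=m_0+k+2\).
We get a stably parallelizable manifold \(Q_2\simeq S^a\) of dimension \(m_0+2k+3\) with a locally free \(\R^k\)-action.
Its handles have index at most \(\dim Q_2-3\).

By general position, a homotopy equivalence \(S^a\rightarrow Q_2\) is homotopic to an embedding with trivial normal bundle.
By Lemma~\ref{lem:recognize}, \(Q_2\) is diffeomorphic to \(S^a\times D^s\) with
\begin{equation*}
s=m_0+2k+3-a=\max(a-1,2k)+2k+3.
\end{equation*}
This does not exceed the bound in Theorem~\ref{thm:blocks}, and the proof is complete. \qed

\end{document}
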